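\documentclass[12pt]{amsart}
\numberwithin{equation}{section}
\usepackage[utf8]{inputenc}
\usepackage{fullpage}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\PS}{P^{\mathrm{SRW}}}
\newcommand{\ES}{E^{\mathrm{SRW}}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theorem*}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title{Moments and exact tail of the directed polymer partition function in arbitrary environments}
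\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the directed polymer in dimension $d\ge3$ with arbitrary i.i.d.\ non-negative weights $Y$ of mean one. We show that the normalized partition function either decays exponentially or is bounded in $L^p$ for every $p<1+2/d$. In the second case, if $Y$ has a moment of order larger than the critical exponent $p^*$, the limit satisfies $\P(W_\infty>t)\sim Ct^{-p^*}$. This asymptotic is new even for bounded or Gaussian environments, and it holds at the critical temperature. We also show that a weak disorder phase exists if and only if $\E[Y^{1+2/d}\log Y]<\infty$.
\end{abstract}

\maketitle

\section{Introduction}

Fix $d\ge3$ and let $(X=(X_j)_{j\ge0},\PS)$ be the simple random walk on $\Z^d$ started at $0$. The environment $((Y_{j,x})_{(j,x)\in\N\times\Z^d},\P)$ consists of independent copies of a random variable $Y$ with
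\begin{equation}\label{eq:standing}
Y\ge0,\qquad \E[Y]=1,\qquad \P(Y=1)<1.
\end{equation}
The normalized \emph{partition function} of the directed polymer and its pinned version are
\[
W_n:=\ES\Big[\prod_{j=1}^nY_{j,X_j}\Big],\qquad W_{n,x}:=\ES\Big[\prod_{j=1}^nY_{j,X_j};X_n=x\Big].
\]
The usual model with potential $\omega$ at inverse temperature $\beta$ is the case $Y=e^{\beta\omega-\lambda(\beta)}$, where $\lambda(\beta):=\log\E[e^{\beta\omega}]$.

The sequence $(W_n)$ is a non-negative martingale for $\F_n:=\sigma(Y_{j,x}\colon j\le n,\,x\in\Z^d)$, and we say that \emph{weak disorder} holds if its limit satisfies $\P(W_\infty>0)>0$. Writing $\theta_{n,x}$ for the time-space shift, we have $W_\infty=\sum_xW_{n,x}\,W_\infty\circ\theta_{n,x}$. Hence $\E[W_\infty\mid\F_n]=W_n\E[W_\infty]$, and weak disorder is equivalent to uniform integrability. In the usual model it holds below a critical value $\beta_{cr}$ and fails above it~\cite{CSY03,CY06}.

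\smallskip
Junk proved that, for $\omega$ bounded from above, weak disorder implies $L^p$-boundedness for some $p>1$ \cite{J21}, and then for all $p<1+2/d$ \cite{J22}. Fukushima and Junk \cite{FJ23} extended the first result to unbounded $\omega$ with a regular upper tail. The strongest results that we know of are due to Junk and Lacoin, and they assume that $Y$ has moments of all orders. They show in \cite{JLtail} that in weak disorder $\P(W_\infty>t)$ lies between two constant multiples of $t^{-p^*}$, where
\[
p^*:=\sup\Big\{p\ge1\colon\sup_n\|W_n\|_p<\infty\Big\},
\]
and that $p^*\ge1+2/d$. They show in \cite{JL24,JL25} that $W_n$ decays exponentially when weak disorder fails, and that $p^*=1+2/d$ at $\beta_{cr}$.

In this paper we prove the moment characterization, with the optimal exponent, under \eqref{eq:standing} alone. We also replace the two-sided tail bound by an exact asymptotic, and we determine which environments have a weak disorder phase.

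\section{Main results}

Set
\[
p_d:=1+\frac2d,\qquad m_n(p):=\sum_{x\in\Z^d}\E\big[W_{n,x}^p\big],
\]
and call $p\ge1$ \emph{admissible} if $m_n(p)\le1$ for all $n\in\N$.

\begin{theorem}\label{thm:main}
Under \eqref{eq:standing}, the following are equivalent.
\begin{enumerate}
\item[(i)] Weak disorder holds.
\item[(ii)] $\sup_n\|W_n\|_p<\infty$ for some $p>1$.
\item[(iii)] There is $C$ such that $\P(\sup_nW_n>t)\le Ct^{-p_d}$ for all $t>0$.
\item[(iv)] $p_d$ is admissible.
\item[(v)] $\limsup_{n\to\infty}\frac1n\log\E[W_n^{1/2}]=0$.
\end{enumerate}
In particular, either $(W_n)$ is bounded in $L^p$ for every $p<p_d$, or it decays exponentially almost surely.
\end{theorem}

\begin{theorem}\label{thm:tail}
Assume \eqref{eq:standing} and weak disorder.
\begin{enumerate}
\item[(i)] The exponent $p^*$ belongs to $[p_d,\infty)$ and is the largest admissible number. Moreover, $\E[Y^{p^*}]<\infty$ and $\P(\sup_nW_n>t)\le Ct^{-p^*}$ for some $C$ and all $t>0$.
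\item[(ii)] If $\E[Y^r]<\infty$ for some $r>p^*$, then the limit
\[
\lim_{t\to\infty}t^{p^*}\,\P(W_\infty>t)
\]
exists and belongs to $(0,\infty)$.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{thm:log}
There are $0<c_d<C_d<\infty$, depending only on $d$, such that under \eqref{eq:standing},
\[
\E[Y^{p_d}\log Y]\le c_d\quad\Longrightarrow\quad\text{weak disorder}\quad\Longrightarrow\quad\E[Y^{p_d}\log Y]\le C_d.
\]
Consequently, the weights $1+\beta(Y-1)$ are in weak disorder for some $\beta\in(0,1]$ if and only if $\E[Y^{p_d}\log Y]<\infty$.
\end{theorem}

\begin{remark}
By Theorem~\ref{thm:tail}, the set of $p>1$ for which $(W_n)$ is $L^p$-bounded is either $(1,p^*)$ or the whole of $\{p>1\colon\E[Y^p]<\infty\}$. This is the general form of the openness statement in \cite{FJ23}.
\end{remark}

\begin{remark}
Theorem~\ref{thm:tail}(ii) is an analogue of the theorems of Kesten \cite{K73} and Goldie \cite{G91} on random linear recursions, but it needs no non-lattice assumption. Its hypothesis is automatic if $\lambda(\beta)<\infty$ for all $\beta\ge0$. In the setting of \cite{JL25} with $\beta_{cr}<\infty$, it gives $\P(W_\infty>t)\sim Ct^{-1-2/d}$ at $\beta_{cr}$. The two-sided bound was expected in \cite{JLtail} to hold under a moment assumption of this kind.
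\end{remark}

\begin{remark}
For weights with a power tail $\P(Y>t)\sim ct^{-\gamma}$, Viveros \cite{V21} showed that a weak disorder phase exists if and only if $\gamma>p_d$. Theorem~\ref{thm:log} contains this criterion and requires no regularity of the tail.
\end{remark}

\section{Moments of the pinned partition function}

It is convenient to start the polymer from a measure. Let $\ell^1_+$ be the set of non-negative summable functions on $\Z^d$. We write $|\cdot|$ for the $\ell^1$ norm of a function, $e_x$ for the unit mass at $x$, and $D$ for the transition operator of $X$. For $\nu\in\ell_+^1$, define a Markov chain by
\[
\nu_0:=\nu,\qquad\nu_n(x):=Y_{n,x}\,(D\nu_{n-1})(x).
\]
Then $|\nu_n|=\sum_x\nu(x)W_n\circ\theta_{0,x}$ is a martingale. In weak disorder it converges in $L^1$ to $W_\infty(\nu):=\sum_x\nu(x)W_\infty\circ\theta_{0,x}$. For $\nu=e_0$ we have $\nu_n(x)=W_{n,x}$. The letters $c,C$ denote positive constants that may change from line to line.

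Since $(\sum_ia_i)^p\ge\sum_ia_i^p$ for $a_i\ge0$ and $p\ge1$, we have
\begin{equation}\label{eq:super}
\E\big[\|\nu_{n+k}\|_p^p\bigm|\F_n\big]\ge m_k(p)\|\nu_n\|_p^p,\qquad m_{n+k}(p)\ge m_n(p)m_k(p).
\end{equation}
Thus, if $p$ is not admissible, then $\E[W_n^p]\ge m_n(p)$ grows exponentially along the multiples of some integer. Each $m_n$ is log-convex and, by Fatou's lemma, lower semicontinuous, with $m_n(1)=1$. So the admissible numbers form a closed interval containing $1$. This interval is bounded. Indeed, if $y>1$ is such that $\P(Y\ge y)>0$ and $n$ is such that $y^n\PS(X_n=0)>1$, then $\P(W_{n,0}>1)>0$.

\smallskip
The next lemma extends the inequality $m_n(p)\le1$ from deterministic times to arbitrary adapted ways of stopping the mass. A \emph{removal scheme} is a pair of $(\F_n)$-adapted sequences $(\bar\nu_n)_{n\ge0}$ and $(\rho_n)_{n\ge1}$ in $\ell^1_+$ such that
\[
\bar\nu_0=e_0,\qquad\bar\nu_n(x)+\rho_n(x)=Y_{n,x}\,(D\bar\nu_{n-1})(x).
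\]

\begin{lemma}\label{lem:removal}
If $p$ is admissible, then every removal scheme satisfies $\sum_{n\ge1}\E[\|\rho_n\|_p^p]\le1$. In particular,
\begin{equation}\label{eq:peak}
\P\Big(\sup_{n,x}W_{n,x}>t\Big)\le t^{-p}\qquad\text{for all }t>0.
\end{equation}
\end{lemma}

\begin{proof}
By linearity, $W_N=|\bar\nu_N|+\sum_{n\le N}\sum_x\rho_n(x)\,W_{N-n}\circ\theta_{n,x}$. Therefore $M_N:=\E[W_N^p]$ satisfies
\[
M_N\ge\sum_{n=1}^N\E[\|\rho_n\|_p^p]\,M_{N-n}.
\]
H\"older's inequality gives $M_N\le(2N+1)^{d(p-1)}m_N(p)$, so $\sum_NM_Ns^N$ is finite and positive for $s\in(0,1)$. Taking generating functions, we get $\sum_n\E[\|\rho_n\|_p^p]s^n\le1$, and we let $s\uparrow1$. To obtain \eqref{eq:peak} for $t\ge1$, remove all the mass at the first time $n$ such that $\max_xW_{n,x}>t$.
\end{proof}

We will also use the spine representation of the size-biased environment, as in \cite{B04}. Let $X'$ be an independent copy of $X$, with expectation $E'$, and let $(\tilde Y_k)$ be i.i.d.\ with law $y\,\P(Y\in\dd y)$, independent of both walks. Under $W_n\,\dd\P$, the environment is obtained by replacing $Y_{k,X_k}$ by $\tilde Y_k$ for $k\le n$. Jensen's inequality for the remaining weights gives
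\begin{equation}\label{eq:spine}
\E[W_n\log W_n]\le\ES\E\Big[\log E'\Big[\prod_{k\le n\colon X'_k=X_k}\tilde Y_k\Big]\Big].
\end{equation}

\section{Estimates at a first passage time}

For $\nu\in\ell^1_+$ and $t\ge|\nu|$, let $\tau_t:=\inf\{n\colon|\nu_n|>t\}$. We begin with a decomposition of the step at time $\tau_t$ that is taken from \cite{FJ23}. On $\{\tau_t\ge n\}$, condition on $\F_{n-1}$ and put $a:=D\nu_{n-1}$, so that $|a|\le t$. Enumerate $\Z^d=\{x_1,x_2,\dots\}$ and let $\iota$ be the first index at which the partial sums of $\sum_ia(x_i)Y_{n,x_i}$ exceed $t$. Then $\{\tau_t=n\}=\{\iota<\infty\}$, and on this event
\begin{equation}\label{eq:split}
|\nu_n|\le t+\|\nu_n\|_\infty+\sum_{i>\iota}a(x_i)Y_{n,x_i}.
\end{equation}
Given $\iota$, the weights in the last sum are independent copies of $Y$.

Our first estimate is a good-$\lambda$ inequality. It says that the mass is unlikely to keep growing unless a single site carries a fixed fraction of it.

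\begin{lemma}\label{lem:good}
In weak disorder, there is a function $\chi$ with $\lim_{\delta\downarrow0}\chi(\delta)=0$ such that, for all $\nu\in\ell^1_+$, $t\ge|\nu|$ and $\delta\in(0,1]$,
\[
\P(\tau_{8t}<\infty)\le\chi(\delta)\,\P(\tau_t<\infty)+\P\big(\tau_t<\infty,\ \|\nu_{\tau_t}\|_\infty>\delta t\big).
\]
\end{lemma}

\begin{proof}
Let $\chi_0(\delta)$ be the supremum of $\E\big|W_\infty(\mu)-|\mu|\big|$ over all $\mu\in\ell^1_+$ with $|\mu|\le1$ and $\|\mu\|_\infty\le\delta$. We can approximate $W_\infty$ in $L^1$ by a bounded function $F$ of finitely many weights with $\E[F]=1$, and the variance of $\sum_x\mu(x)F\circ\theta_{0,x}$ is at most $C_F\delta$. Hence $\chi_0(\delta)\to0$ as $\delta\downarrow0$.

Suppose that $\|\nu_{\tau_t}\|_\infty\le\delta t$ and $|\nu_{\tau_t}|>4t$. Then the sum in \eqref{eq:split}, restricted to the terms not exceeding $\delta t$, is larger than $2t$. Given $\iota$, this restricted sum has mean at most $t$ and variance at most $\delta t^2$. By Chebyshev's inequality, this case has probability at most $\delta\,\P(\tau_t<\infty)$.

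Suppose instead that $\|\nu_{\tau_t}\|_\infty\le\delta t$ and $|\nu_{\tau_t}|\le4t$. Doob's inequality for the chain restarted from $\nu_{\tau_t}/(4t)$ shows that the conditional probability of $\{\tau_{8t}<\infty\}$ is at most $\chi_0(\delta)$. So we may take $\chi(\delta):=\delta+\chi_0(\delta)$.
\end{proof}

The second estimate controls the overshoot. For $\nu=e_0$ and weights with all moments finite, it was proved in \cite{JLtail}. It is only needed for Theorem~\ref{thm:tail}(ii).

\begin{lemma}\label{lem:over}
Suppose that $r>1$ is not admissible and that $\E[Y^r]<\infty$. There is $C$ such that, for all $\nu\in\ell^1_+$ and $t\ge|\nu|$,
\[
\E\big[|\nu_{\tau_t}|^r;\tau_t<\infty\big]\le Ct^r\,\P(\tau_t<\infty).
\]
\end{lemma}

\begin{proof}
Write $\tau:=\tau_t$, $b:=\E[Y^r]\ge1$ and $N_n:=\|\nu_n\|_r^r$. By Jensen's inequality, the sum in \eqref{eq:split} has conditional $r$-th moment at most $bt^r$. It therefore suffices to bound $\E[N_\tau;\tau<\infty]$. Choose $k$ with $m_k(r)>1$, let $T$ be a multiple of $k$, and set
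\[
O:=\E[N_\tau;\tau\le T],\qquad S:=\E\Big[\sum_{n<\tau\wedge T}N_n\Big]<\infty.
\]
We have $\|D\nu_{n-1}\|_r^r\le N_{n-1}\le t^r$ for $n\le\tau$. Separating the sites where the last weight exceeds $K$, we get
\begin{equation}\label{eq:O}
O\le(Kt)^r\,\P(\tau<\infty)+\E[Y^r;Y>K]\,S.
\end{equation}
Let $\sigma:=k\lceil(\tau\wedge T)/k\rceil$. By \eqref{eq:super} and the bound $\E[N_{n+1}\mid\F_n]\le bN_n$,
\[
b^k\,\E[N_{\tau\wedge T}]\ge\E[N_\sigma]\ge(m_k(r)-1)\sum_{i\ge0}\E[N_{ik};\tau\wedge T>ik]\ge\frac{m_k(r)-1}{kb^k}\,S.
\]
Thus $S\le C(O+\E[N_T;\tau>T])$. Inserting this into \eqref{eq:O} and taking $K$ large, we obtain
\[
O\le Ct^r\,\P(\tau<\infty)+\E[N_T;\tau>T].
\]
It remains to see that the last term vanishes as $T\to\infty$. On $\{\tau>T\}$ we have $N_T\le t\|\nu_T\|_\infty^{r-1}\le t^r$, so it is enough that $\|\nu_n\|_\infty\to0$ in probability. Since $Y$ is not constant, there is $\eps>0$ such that $\P(|Y-z|\ge\eps)\ge\eps$ for all real $z$. Apply this to the weight at a site where $D\nu_n$ is maximal. Given $\F_n$, the increment $|\nu_{n+1}|-|\nu_n|$ then has modulus at least $\eps\|\nu_n\|_\infty/(2d)$ with probability at least $\eps$. As $|\nu_n|$ converges almost surely, the claim follows.
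\end{proof}

\section{Proof of Theorem~\ref{thm:main}}

The theorem follows from three propositions.

\begin{proposition}\label{prop:decay}
If $p_d$ is not admissible, then $\E[W_n^{1/2}]$ decays exponentially.
\end{proposition}

\begin{proposition}\label{prop:weak}
If some $p>1$ is admissible, then weak disorder holds.
\end{proposition}

\begin{proposition}\label{prop:upper}
If weak disorder holds and $p$ is admissible, then $\P(\sup_nW_n>t)\le Ct^{-p}$ for all $t>0$.
\end{proposition}

Indeed, the implications (iii)$\Rightarrow$(ii)$\Rightarrow$(i)$\Rightarrow$(v) are clear. Proposition~\ref{prop:decay} gives (v)$\Rightarrow$(iv), and the other two propositions give (iv)$\Rightarrow$(iii). If (v) fails, the almost sure decay follows from the Borel--Cantelli lemma.

\begin{proof}[Proof of Proposition~\ref{prop:upper}]
Take $\nu=e_0$ and $h_t:=t^p\,\P(\tau_t<\infty)$ for $t\ge1$. Choose $\delta$ such that $8^p\chi(\delta)\le1/2$. Lemma~\ref{lem:good} and \eqref{eq:peak} give $h_{8t}\le h_t/2+(8/\delta)^p$, so $h$ is bounded.
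\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:decay}]
We look for high values of shifted partition functions along the spine, as in \cite{JL24}, and then use the coarse-graining of \cite{L10}.

By lower semicontinuity, some $p\in(1,p_d)$ is not admissible. So there is $c>0$ such that $\E[W_s^p]\ge e^{cs}$ for infinitely many $s$. Fix $q\in(p,p_d)$. For every large such $s$, there is $t\ge e^{cs}$ with
\[
\alpha:=\E[W_s;W_s\ge t]\ge t^{1-q}.
\]
Otherwise we would have
\[
\E[W_s^p]=(p-1)\int_0^\infty t^{p-2}\,\E[W_s;W_s\ge t]\,\dd t\le e^{c(p-1)s}+\frac{p-1}{q-p}<e^{cs}.
\]
For $R\ge2$, put $\ell:=\lceil R/\alpha\rceil$, $n:=s\ell$, $b:=\lfloor\sqrt n\rfloor$ and $I_y:=by+[0,b)^d$ for $y\in\Z^d$. Consider the event
\[
A:=\big\{W_s\circ\theta_{js,x}\ge t\text{ for some }0\le j<\ell\text{ and }x\in[-Rb,Rb]^d\big\}\in\F_n.
\]
Since $\P(W_s\ge t)\le\alpha/t$, a union bound gives
\[
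\P(A)\le\ell(3Rb)^d\alpha/t\le C_R\,s^{d/2}\,t^{(q-1)d/2-1}.
\]
For fixed $R$ this tends to $0$ as $s\to\infty$, because $(q-1)d/2<1$. On the other hand, the Markov property and the independence of the time slabs give
\[
\E\,\ES\Big[\prod_{k=1}^nY_{k,X_k}\prod_{j=0}^{\ell-1}\1_{\{W_s\circ\theta_{js,X_{js}}<t\}}\Big]=(1-\alpha)^\ell\le e^{-R}.
\]
A walk started in $I_0$ leaves $[-Rb,Rb]^d$ by time $n$ with probability at most $C/R^2$. Hence $\E[\1_{A^c}\,W_n\circ\theta_{0,z}]\le e^{-R}+C/R^2$ for $z\in I_0$. Setting $g:=R^{-1}\1_A+\1_{A^c}$, we obtain
\[
h(y):=\max_{z\in I_0}\E\Big[g\sum_{x\in I_y}W_{n,x-z}\circ\theta_{0,z}\Big]\le C\min\big(R^{-1},e^{-c\|y\|^2}\big),
\]
where the second bound is the Gaussian tail bound for $X_n$ and the constants depend only on $d$. Fix $R$ such that this bound forces $\sum_y\sqrt{2h(y)}\le1/2$. Then fix $s$ such that $\E[g^{-1}]\le1+R\,\P(A)\le2$.

Let $W(y_1,\dots,y_m)$ be the contribution to $W_{mn}$ of the paths with $X_{in}\in I_{y_i}$ for all $i\le m$. Put $y_0:=0$ and $g_i:=g\circ\theta_{(i-1)n,by_{i-1}}$. These variables depend on disjoint time slabs, so the Cauchy--Schwarz inequality gives
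\[
\E\big[W(y_1,\dots,y_m)^{1/2}\big]^2\le\E\Big[\prod_ig_i^{-1}\Big]\,\E\Big[W(y_1,\dots,y_m)\prod_ig_i\Big]\le\prod_{i=1}^m2h(y_i-y_{i-1}).
\]
Summing the square roots over $y_1,\dots,y_m$, we get $\E[W_{mn}^{1/2}]\le2^{-m}$. This is enough, since $(W_k^{1/2})$ is a supermartingale.
\end{proof}

For Proposition~\ref{prop:weak}, let $G:=\sum_{k\ge1}\PS(X_{2k}=0)$. In the boundary case $G\Var(Y)=1$ we use the following result on the random walk pinning model, which plays the same role in \cite{JL24}.

\begin{theorem*}[{\cite[Theorems 1.1 and 1.2]{BS10}, \cite[Theorem 2.8 and Remark 2.11]{BT10}}]
For $d\ge3$ there is $z>1+1/G$ such that
\begin{equation}\label{eq:RWPM}
\lim_{n\to\infty}\frac1n\ES\Big[\log E'\big[z^{\#\{1\le k\le n\colon X'_k=X_k\}}\big]\Big]=0.
\end{equation}
\end{theorem*}

\begin{proof}[Proof of Proposition~\ref{prop:weak}]
If $G\Var(Y)<1$, then $\E[W_n^2]\le\sum_{k\ge0}(G\Var(Y))^k<\infty$ and we are done.

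\smallskip
Suppose next that $G\Var(Y)\in(1,\infty]$. We apply the Green function method of \cite{CH06,JL24} to a removal scheme. Choose $L\ge1$ and $\kappa\in(0,G)$ such that $(G-\kappa)\Var(Y\1_{\{Y\le y\}})\ge1$ for all $y\ge L$, and let $t:=2^{1/(p-1)}$. With $a_n:=D\bar\nu_{n-1}$, define
\[
\bar\nu_n(x):=a_n(x)Y_{n,x}\,\1_{\{a_n(x)\le t,\ a_n(x)Y_{n,x}\le Lt\}},\qquad\rho_n(x):=a_n(x)Y_{n,x}-\bar\nu_n(x).
\]
Then $\bar\nu_n\le Lt$ and $a_n\le Lt$. Put $\bar\rho_n(x):=\E[\rho_n(x)\mid\F_{n-1}]$ and $v_n(x):=\Var(\bar\nu_n(x)\mid\F_{n-1})$. Considering the cases $a_n(x)\le t$ and $a_n(x)>t$ separately, we find
\begin{equation}\label{eq:cases}
\E[\rho_n(x)^p\mid\F_{n-1}]\ge t^{p-1}\bar\rho_n(x),\qquad Gv_n(x)-a_n(x)^2\ge\kappa v_n(x)-Lt\,\bar\rho_n(x).
\end{equation}
The first inequality and Lemma~\ref{lem:removal} yield
\begin{equation}\label{eq:loss}
\sum_{n\ge1}\E[|\bar\rho_n|]\le\tfrac12.
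\end{equation}

Let $\Gamma:=\sum_{k\ge1}D^{2k}$ and $J(\mu):=\langle\mu,\Gamma\mu\rangle=\sum_{k\ge1}\|D^k\mu\|_2^2$. For $0\le\mu\le Lt$ we have
\[
\|\Gamma\mu\|_\infty\le\sum_{k\ge1}\min(Lt,Ck^{-d/2}|\mu|)\le C|\mu|^{2/d},\qquad J(\mu)\le C|\mu|^{p_d}.
\]
Moreover, $J(\bar\nu_{n-1})=\|a_n\|_2^2+J(a_n)$ and
\[
\E[J(\bar\nu_n)\mid\F_{n-1}]=J(a_n-\bar\rho_n)+G|v_n|\ge J(a_n)-2\langle\bar\rho_n,\Gamma a_n\rangle+G|v_n|.
\]
With the second inequality in \eqref{eq:cases}, this gives
\[
\E[J(\bar\nu_n)\mid\F_{n-1}]-J(\bar\nu_{n-1})\ge\kappa|v_n|-C\big(1+|\bar\nu_{n-1}|^{2/d}\big)|\bar\rho_n|.
\]
For $M\ge1$ and $N\in\N$, let $\sigma:=N\wedge\inf\{n\colon|\bar\nu_n|>M\}$ and $Q:=\E[|\bar\nu_\sigma|^2]<\infty$. Summing the last inequality up to $\sigma$ and using \eqref{eq:loss}, we get
\[
Q\le1+\E\Big[\sum_{n\le\sigma}|v_n|\Big]\le C\,\E[J(\bar\nu_\sigma)]+CM^{2/d}\le CQ^{p_d/2}+CM^{2/d}.
\]
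Since $p_d<2$, it follows that $Q\le CM^{2/d}$, uniformly in $N$ and $M$. So we can fix $M$ such that $\E[|\bar\nu_\sigma|;|\bar\nu_\sigma|>M]\le Q/M\le1/4$ for all $N$. By \eqref{eq:loss} we also have $\E[|\bar\nu_\sigma|]\ge1/2$. On $\{|\bar\nu_\sigma|\le M\}$ we have $\sigma=N$ and $|\bar\nu_N|\le W_N$. Therefore $\E[W_N\wedge M]\ge1/4$ for all $N$, which implies weak disorder.

\smallskip
Finally, suppose that $G\Var(Y)=1$. Multiply the weights by independent, identically distributed, non-negative variables of mean one, so that the new weights $Y'$ satisfy $1+1/G<\E[(Y')^2]\le z$. Let $W'_n$ be their partition function. By \eqref{eq:spine}, Jensen's inequality for the spine weights, and \eqref{eq:RWPM}, we have $\E[W_n'\log W_n']=o(n)$. Jensen's inequality under $W_n'\,\dd\P$ then gives
\[
\E[(W_n')^{1/2}]\ge\exp\big(-\tfrac12\E[W_n'\log W_n']\big)=e^{-o(n)}.
\]
By Proposition~\ref{prop:decay}, $p_d$ is admissible for $Y'$, and by the previous case $(W_n')$ is uniformly integrable. So is $(W_n)$, because $W_n$ is the conditional expectation of $W_n'$ given the original weights.
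\end{proof}

\section{Proof of Theorem~\ref{thm:tail}}

\textbf{Part (i)} is now immediate. Let $\bar p<\infty$ be the largest admissible number. Then $\bar p\ge p_d$ by Theorem~\ref{thm:main}, and $p^*\le\bar p$ by \eqref{eq:super}. Proposition~\ref{prop:upper} gives $p^*\ge\bar p$ and the tail bound. The moment bound follows from $m_1(p^*)=(2d)^{1-p^*}\E[Y^{p^*}]\le1$.

\smallskip
For \textbf{part (ii)}, we write $p:=p^*$ and fix $r>p$ with $\E[Y^r]<\infty$. Lemma~\ref{lem:over} applies to this $r$. We express the tail through a harmonic function of the chain $(\nu_n)$ and compare it with a homogeneous harmonic function $V$. The ratio of the two converges because, with probability bounded below, the chain forgets both the shape and the size of its initial condition.

To make the last statement precise, let $\M$ be the set of $\mu\in\ell^1_+$ supported on a single parity class of $\Z^d$. This set is preserved by the chain. Define
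\[
\T(\delta,K):=\{\mu\in\M\colon\|\mu\|_\infty\ge\delta,\ |\mu|\le K\}.
\]

\begin{lemma}\label{lem:steer}
There is $\phi\in\M$ with $|\phi|=1$ and the following property. For all $\delta,K,\eta>0$ there are $b\ge1$, $n\in\N$ and $\pi>0$ such that, for every $\mu\in\T(\delta,K)$,
\[
\P\big(|b^{-1}\mu_n-\phi(\cdot-x)|\le\eta\text{ for some }x\in\Z^d\big)\ge\pi.
\]
\end{lemma}

We prove this lemma at the end of the section.

\smallskip
\emph{Step 1: the functions $U_u$.} For $u>0$ and $\nu\in\ell^1_+$, let
\[
U_u(\nu):=u^{p-1}\,\E[(W_\infty(\nu)-u)_+].
\]
It suffices to show that $U_u(e_0)$ has a positive and finite limit as $u\to\infty$. Indeed, $U_u(e_0)=u^{p-1}\int_u^\infty\P(W_\infty>t)\,\dd t$, and the integrand is monotone, so the monotone density theorem \cite[Section 1.7.3]{BGT} then gives the result.

The function $U_u$ is convex, non-decreasing and translation invariant, and
\begin{equation}\label{eq:scale}
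U_u(s\nu)=s^p\,U_{u/s}(\nu)\qquad(s>0).
\end{equation}
Part (i) gives $\sup_uU_u(e_0)<\infty$. Together with Jensen's inequality, this shows that $H=U_u$ satisfies, uniformly in $u$,
\begin{equation}\label{eq:lip}
0\le H(\nu)\le C|\nu|^p,\qquad|H(\nu)-H(\nu')|\le C(|\nu|+|\nu'|)^{p-1}|\nu-\nu'|.
\end{equation}
For the second bound, compare both arguments with $\nu\wedge\nu'$ and note that convexity gives $H(\mu+\mu')-H(\mu)\le\frac{|\mu'|}{M}H(\mu+M\mu'/|\mu'|)$ for $\mu,\mu'\in\ell^1_+$ and $M\ge|\mu'|>0$. By the Markov property, $H=U_u$ also satisfies
\begin{equation}\label{eq:harm}
H(\nu)=\E[H(\nu_n)],\qquad H(\nu)=\E[H(\nu_{\tau_t});\tau_t<\infty]
\end{equation}
for $n\in\N$ and $|\nu|\le t\le u$. Here we used that $W_\infty(\nu)\le u$ on $\{\tau_t=\infty\}$.

Next we bound $U_u(e_0)$ from below by the argument of \cite{J21,JLtail}. Let $\nu=e_0$, $t\ge1$ and $q\in(p,r]$. The Markov property and Jensen's inequality give
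\[
\E[W_n^q]\le t^q+\E[W_{\tau_t}^q;\tau_t<\infty]\,\E[W_n^q].
\]
The moments $\E[W_n^q]$ are finite but unbounded in $n$, so $\E[W_{\tau_t}^q;\tau_t<\infty]\ge1$. By Lemma~\ref{lem:over} and Jensen's inequality, we get $1\le Ct^q\,\P(\tau_t<\infty)$ with $C$ independent of $q$. Letting $q\downarrow p$ and using optional stopping, we conclude that
\begin{equation}\label{eq:lower}
U_u(e_0)\ge u^p\,\P(\tau_{2u}<\infty)\ge c\qquad(u\ge1).
\end{equation}

\smallskip
\emph{Step 2: the function $V$.} Since $\ell^1_+$ is separable and \eqref{eq:lip} is uniform in $u$, there is a sequence $T_j\to\infty$ such that
\[
V(\nu):=\lim_{j\to\infty}\frac1{T_j}\int_0^{T_j}U_{e^s}(\nu)\,\dd s
\]
exists for all $\nu\in\ell^1_+$. This function is non-decreasing, translation invariant and satisfies \eqref{eq:lip}. It satisfies \eqref{eq:harm} for all $t\ge|\nu|$, by dominated convergence and Lemma~\ref{lem:over}. By \eqref{eq:scale} and \eqref{eq:lower},
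\begin{equation}\label{eq:V}
V(s\nu)=s^pV(\nu),\qquad V(\nu)\ge c\|\nu\|_\infty^p.
\end{equation}

\smallskip
\emph{Step 3: localization at the first passage time.} From now on, $\nu$ ranges over $\M_1:=\{\nu\in\M\colon|\nu|\le1\}$, and all terms $o(1)$ are uniform over $\M_1$. For $t\ge1$, set
\[
h_t(\nu):=t^p\,\P(\tau_t<\infty),\qquad h_{t,\delta}(\nu):=t^p\,\P(\tau_t<\infty,\ \|\nu_{\tau_t}\|_\infty>\delta t).
\]
From \eqref{eq:lip}, \eqref{eq:harm}, \eqref{eq:V} and Lemmas~\ref{lem:good} and~\ref{lem:over}, we have
\begin{equation}\label{eq:comp}
U_t\le Ch_t,\qquad c\delta^ph_{t,\delta}\le V\le Ch_t,\qquad8^{-p}h_{8t}\le\chi(\delta)h_t+h_{t,\delta}.
\end{equation}
Choosing $\delta$ with $8^p\chi(\delta)\le1/2$ gives $h_{8t}\le h_t/2+CV$. By iteration,
\begin{equation}\label{eq:hV}
h_t\le C\qquad\text{and}\qquad h_t\le CV+o(1)\quad\text{as }t\to\infty.
\end{equation}
Now let $\delta\in(0,1]$ and $K\ge1$ be arbitrary. By \eqref{eq:comp} we have $h_{t,\delta}\ge cV-\chi(\delta)h_t$, and by Lemma~\ref{lem:over} we have $t^p\,\P(\tau_t<\infty,|\nu_{\tau_t}|>Kt)\le CK^{-r}h_t$. In view of \eqref{eq:hV}, we can thus fix $\delta$, $K$ and $c_1>0$ such that $\T:=\T(\delta,K)$ satisfies
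\begin{equation}\label{eq:tight}
t^p\,\P(\tau_t<\infty,\ \nu_{\tau_t}/t\in\T)\ge c_1V(\nu)-o(1)\quad\text{as }t\to\infty.
\end{equation}

\smallskip
\emph{Step 4: the oscillation vanishes.} Let $c_+$ be the smallest and $c_-$ the largest real number such that
\[
c_-V-o(1)\le U_u\le c_+V+o(1)\quad\text{on }\M_1,\text{ as }u\to\infty.
\]
These numbers exist and satisfy $0\le c_-\le c_+<\infty$, by \eqref{eq:comp}, \eqref{eq:hV} and the fact that $V$ is bounded on $\M_1$ with $V(e_0)>0$. If $c_-=c_+$, then $U_u(e_0)$ converges, its limit is positive by \eqref{eq:lower}, and we are done.

Suppose that $\Delta:=c_+-c_->0$. The functions $c_+V-U_u$ and $U_u-c_-V$ add up to $\Delta V$. So one of these two families, which we denote by $H_u$, satisfies $H_v(\phi)\ge\Delta V(\phi)/2$ for all $v$ in an unbounded set $\mathcal V$. The family $H_u$ satisfies \eqref{eq:scale} and \eqref{eq:harm}. On $\M_1$ it is uniformly bounded and at least $-o(1)$. Since $H_u(\mu)=|\mu|^pH_{u/|\mu|}(\mu/|\mu|)$ and $r>p$, it follows that
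\begin{equation}\label{eq:neg}
H_u(\mu)\ge-\eps(u)(1+|\mu|^r)\quad\text{for all }\mu\in\M,\qquad\text{where }\lim_{u\to\infty}\eps(u)=0.
\end{equation}
By \eqref{eq:lip}, there is $\eta>0$ such that $H_v(\mu)\ge\Delta V(\phi)/4$ whenever $v\in\mathcal V$ and $\mu$ is within distance $\eta$ of a translate of $\phi$. Let $b,n,\pi$ be given by Lemma~\ref{lem:steer} for $\delta,K,\eta$. For $\mu\in\T$ and all large $v\in\mathcal V$,
\[
H_{bv}(\mu)=\E[H_{bv}(\mu_n)]\ge\tfrac14\pi b^p\Delta V(\phi)-\eps(bv)\big(1+K^r\E[Y^r]^n\big)\ge\tfrac18\pi b^p\Delta V(\phi)=:c_2.
\]
The constant $c_2>0$ does not depend on $v$. For such $v$, for $\nu\in\M_1$ and for real $t\to\infty$, we now use \eqref{eq:neg}, \eqref{eq:tight}, Lemma~\ref{lem:over} and \eqref{eq:hV} to get
\[
H_{tbv}(\nu)=t^p\,\E[H_{bv}(\nu_{\tau_t}/t);\tau_t<\infty]\ge c_1c_2V(\nu)-o(1)-C\eps(bv).
\]
Thus $\liminf_{u\to\infty}\inf_{\M_1}(H_u-c_1c_2V)\ge-C\eps(bv)$. Letting $v\to\infty$ in $\mathcal V$, we see that this lower limit is non-negative. So either $c_+$ can be lowered by $c_1c_2$ or $c_-$ can be raised by $c_1c_2$. This contradiction proves Theorem~\ref{thm:tail}.

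\begin{proof}[Proof of Lemma~\ref{lem:steer}]
We first construct a suitable deterministic environment. Choose $y_-<1<y_+$ in the support of $Y$. Let $y_L$ be the function equal to $y_+$ on $B_L:=[-L,L]^d$ and to $y_-$ elsewhere. Consider the operator $A_L:=(y_LD)^2$ on $\ell^1$ of the even sublattice, and let $\lambda_L\le y_+^2$ be its spectral radius. Comparison with the walk killed outside $B_L$ shows that $\lambda_L\to y_+^2$. Fix $L_0$ such that $\lambda_L>1$ for all $L\ge L_0$.

The operator $A_L-y_-^2D^2$ has finite rank, so the essential spectral radius of $A_L$ is less than $1$. Moreover, $A_L$ has a non-negative kernel, which is irreducible with positive diagonal on the even sites where $y_L>0$, and these sites carry its range. By the Perron--Frobenius theorem for quasi-compact positive operators \cite[Chapter V]{S74}, for $L\ge L_0$,
\begin{equation}\label{eq:PF}
\lambda_L^{-k}A_L^k\longrightarrow\langle\psi_L,\cdot\rangle\,\phi_L\qquad\text{in operator norm as }k\to\infty.
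\end{equation}
Here $\phi_L\ge0$ is an eigenfunction with $|\phi_L|=1$, the function $\psi_L\ge0$ is bounded, and both are positive at $0$. We have $\lambda_L=|A_L\phi_L|<y_+^2$, since equality would make $\phi_L$ a finitely supported invariant measure for $D^2$. Set $\phi:=\phi_{L_0}$.

Since $\lambda_L$ tends to $y_+^2$ strictly from below, there are $L_0<L<L'$ such that $\gamma:=\lambda_{L'}/\lambda_L\in(1,1+\eta)$. Let $\mu\in\T(\delta,K)$. After a translation we may assume that $\mu(0)\ge\delta$. Then
\[
\alpha:=\delta\psi_{L'}(0)\le\langle\psi_{L'},\mu\rangle\le K\|\psi_{L'}\|_\infty=:\alpha'.
\]
Fix $J$ with $\gamma^J\ge\alpha'/\alpha$. There is $j=j(\mu)\in\{0,\dots,J\}$ such that $\gamma^j\langle\psi_{L'},\mu\rangle\in[\alpha',(1+\eta)\alpha']$. Define
\[
A:=A_{L_0}^k\,A_L^{k+J-j}\,A_{L'}^{k+j},\qquad b:=\alpha'\langle\psi_{L_0},\phi_L\rangle\langle\psi_L,\phi_{L'}\rangle\,\lambda_{L_0}^k\lambda_L^{k+J}\lambda_{L'}^k.
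\]
By \eqref{eq:PF}, we can fix $k$, independently of $\mu$, such that $|A\mu-b\phi|\le2\eta b$ and $b\ge\max(1,3K/\eta)$. The operator $A$ is the evolution over $n:=2(3k+J)$ steps in a deterministic environment with values $y_\pm$. Neither $b$ nor $n$ depends on $\mu$.

Now condition on the event that all weights in $[1,n]\times B_{L'+2n}$ are within $\zeta$ of these deterministic values, where $0<\zeta<1-y_-$. Its probability is bounded below independently of $\mu$. Write $\mu=\mu'+\mu''$ with $\mu':=\mu\1_{B_{L'+n}}$. The evolution of $\mu'$ only involves the conditioned weights, so for $\zeta$ small,
\[
|\mu'_n-A\mu'|\le K\big((y_++\zeta)^n-y_+^n\big)\le\eta b.
\]
Paths starting in the support of $\mu''$ do not reach $B_{L'}$ by time $n$. Hence $|A\mu''|\le K$, and the conditional mean of $|\mu_n''|$ is at most $K$. With conditional probability at least $1/2$ we thus have $|\mu''_n|\le2K$, and then $|\mu_n-b\phi|\le3\eta b+3K\le4\eta b$. Replacing $\eta$ by $\eta/4$ finishes the proof.
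\end{proof}

\section{Proof of Theorem~\ref{thm:log}}

We first prove the \textbf{necessary condition}. In weak disorder $p_d$ is admissible, and $m_1(p_d)\le1$ gives $\E[Y^{p_d}]\le(2d)^{2/d}$. Let $\Lambda:=2d\cdot2^{d/2}$. Consider the scheme that removes all the mass at $(n,x)$ if $Y_{n,x}>\Lambda n^{d/2}$, and removes nothing there otherwise. Since
\[
\sum_{k\ge1}\E[Y;Y>\Lambda k^{d/2}]\le\E[Y(Y/\Lambda)^{2/d}]\le\tfrac12,
\]
we have
\[
\E[D\bar\nu_{n-1}(x)]=\PS(X_n=x)\prod_{k<n}\big(1-\E[Y;Y>\Lambda k^{d/2}]\big)\ge\tfrac12\PS(X_n=x).
\]
The local limit theorem gives $\sum_x\PS(X_n=x)^{p_d}\ge c/n$. By Lemma~\ref{lem:removal} and Jensen's inequality,
\[
1\ge\sum_{n\ge1}\frac cn\,\E[Y^{p_d};Y>\Lambda n^{d/2}]\ge\frac{2c}d\,\E[Y^{p_d}\log_+(Y/\Lambda)].
\]
All constants depend only on $d$, so $\E[Y^{p_d}\log Y]\le C_d$.

\smallskip
For the \textbf{sufficient condition}, we show that $\E[W_n\log W_n]$ is bounded, which implies uniform integrability. We compare \eqref{eq:spine} with the hierarchical pinning model of \cite{DHV92}. The logarithmic condition is suggested by the criterion of \cite{CEGM84} for the related recursion of Derrida and Retaux \cite{DR14}. Constants again depend only on $d$.

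Let $B:=2^{d/2}>2$. Expanding the product in \eqref{eq:spine} and using $\PS(X_k=x)\le C_0k^{-d/2}$, we get $\E[W_n\log W_n]\le\E[\log Z]$, where
\[
Z:=\sum_{l\ge0}\ \sum_{0=t_0<t_1<\dots<t_l\le n}\ \prod_{i=1}^l\xi_{t_i}B^{-3}(t_i-t_{i-1})^{-d/2},\qquad\xi_k:=C_0B^3(\tilde Y_k-1)_+.
\]
We extend $(\xi_k)$ to an i.i.d.\ sequence indexed by $\Z$. Choose $N$ with $2^N>n$, and let $\mathsf u$ be uniform on $\{0,\dots,2^N-1\}$, with law $P_{\mathsf u}$ and expectation $E_{\mathsf u}$. A \emph{block of level $k$} is a set $\Z\cap[j2^k-\mathsf u,(j+1)2^k-\mathsf u)$ with $j\in\Z$. For $s<t$, let $k(s,t)$ be the smallest level of a block containing both $s$ and $t$. If $0\le s<t\le n$, then $P_{\mathsf u}(k(s,t)>k)\le(t-s)2^{-k}$ for all $k\ge0$. Hence $E_{\mathsf u}[k(s,t)]\le\log_2(t-s)+3$, that is,
\[
B^{-3}(t-s)^{-d/2}\le B^{-E_{\mathsf u}[k(s,t)]}.
\]
Define $Z_{\mathsf u}$ in the same way as $Z$, with $B^{-k(t_{i-1},t_i)}$ in place of $B^{-3}(t_i-t_{i-1})^{-d/2}$. Each term of $Z$ is at most the geometric mean over $\mathsf u$ of the corresponding term of $Z_{\mathsf u}$. By H\"older's inequality, $\log Z\le E_{\mathsf u}[\log Z_{\mathsf u}]$.

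Now fix $\mathsf u$. For a block $I$ of level $k$, put
\[
S(I):=B^{-k}\sum_{l\ge1}\ \sum_{\substack{t_1<\dots<t_l\\t_1,\dots,t_l\in I}}\xi_{t_1}\prod_{i=2}^l\xi_{t_i}B^{-k(t_{i-1},t_i)}.
\]
Its law depends only on $k$, and we let $S_k$ have this law. If $I'$ and $I''$ are the two halves of $I$, then $S(I')$ and $S(I'')$ are independent and
\begin{equation}\label{eq:rec}
S(I)=B^{-1}\big(S(I')+S(I'')+B^{-1}S(I')S(I'')\big).
\end{equation}
Let $I_k$ be the half of the block of level $k+1$ containing $0$ that does not itself contain $0$. A sequence $0=t_0<t_1<\cdots$ can enter $I_k$ only by a step of level $k+1$. Therefore $Z_{\mathsf u}\le\prod_k(1+S(I_k))$. With $g(s):=\min(s,s^{2/d})$, we obtain
\begin{equation}\label{eq:ent}
\E[W_n\log W_n]\le\sum_{k\ge0}\E[\log(1+S_k)]\le\frac d2\sum_{k\ge0}\E[g(S_k)].
\end{equation}

To bound this sum, we use the function $f(s):=\sum_{j\ge0}2^jg(sB^{-j})$. It is concave and increasing, with $f(0)=0$ and
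\begin{equation}\label{eq:f}
2f(s/B)=f(s)-g(s).
\end{equation}
Since $B^{2/d}=2$, it is comparable to $s$ on $[0,1]$ and to $s^{2/d}\log(es)$ on $[1,\infty)$. We claim that, for all $s,s'\ge0$,
\begin{equation}\label{eq:fineq}
f\Big(\frac{s+s'+ss'}B\Big)\le f(s/B)+f(s'/B)+C_1\big(f(s)g(s')+f(s')g(s)\big).
\end{equation}
We may assume that $s'\le s$. If $s'\le1$, concavity bounds the left-hand side by $(1+s')f(s/B)+f(s'/B)$, and $s'=g(s')$. If $s'>1$, the left-hand side is at most $f(3ss')\le C(ss')^{2/d}\log(es^2)\le C_1f(s)g(s')$. This proves the claim.

By \eqref{eq:rec}, \eqref{eq:f} and \eqref{eq:fineq},
\[
\E[f(S_{k+1})]\le\E[f(S_k)]-\E[g(S_k)]\big(1-2C_1\E[f(S_k)]\big).
\]
If $\E[f(S_0)]\le1/(4C_1)$, then by induction $\E[f(S_k)]$ is non-increasing and $\sum_k\E[g(S_k)]\le2\E[f(S_0)]$. Weak disorder then follows from \eqref{eq:ent}.

It remains to bound $\E[f(S_0)]=\E[Yf(C_0B^3(Y-1)_+)]$. The function $\Psi(y):=y^{p_d}\log y-y+1$ is continuous, non-negative, vanishes only at $y=1$, and is equivalent to $y^{p_d}\log y$ at infinity. Hence, for some $C_2$,
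\[
yf\big(C_0B^3(y-1)_+\big)\le\frac1{8C_1}+C_2\Psi(y)\qquad(y\ge0).
\]
Since $\E[\Psi(Y)]=\E[Y^{p_d}\log Y]$, we can take $c_d:=1/(8C_1C_2)$.

The last assertion of the theorem follows from the two implications. For $\beta\in(0,1]$, the quantity $\E[\Psi(1+\beta(Y-1))]$ is finite if and only if $\E[Y^{p_d}\log Y]$ is finite, and in that case it tends to $0$ as $\beta\downarrow0$ by dominated convergence.

\section{Discussion on the exponent and the moment assumption}

The exponent $p_d$ in Theorem~\ref{thm:main} cannot be improved. Take $Y$ with $\E[Y^{p_d}\log Y]<\infty$ and $\E[Y^r]=\infty$ for all $r>p_d$. By Theorem~\ref{thm:log}, the weights $1+\beta(Y-1)$ are in weak disorder for small $\beta>0$, while $W_1$ has no moment of order larger than $p_d$. For light tails, the same value is attained at $\beta_{cr}$ \cite{JL24,JL25}.

The moment assumption in Theorem~\ref{thm:tail}(ii) cannot be dropped. Suppose that $G\Var(Y)<1$ and that $\E[Y^r]=\infty$ for all $r>2$. Then $(W_n)$ is bounded in $L^2$ and $p^*=2$, so $t^{p^*}\P(W_\infty>t)\to0$. In this example the set of exponents $p>1$ for which $(W_n)$ is $L^p$-bounded is $(1,2]$, which is not open.

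When $Y$ has no moment of order larger than $p^*$, our only result on the tail is the upper bound of Theorem~\ref{thm:tail}(i), and we do not know exactly when it is sharp. Our proof also gives no explicit expression for the limit in Theorem~\ref{thm:tail}(ii).

\end{document}
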